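\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{The Thurston norm and hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A second homology class $\alpha$ in a cover of a $3$-manifold $M$ has a Thurston norm $x(\alpha)$. It also has a growth rate $h(\alpha)$, obtained by counting the loops of $M$ according to the intersection numbers of their lifts with $\alpha$. We prove that
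$$\vol(M)=\frac{\pi}{2}\,\inf_\alpha\, x(\alpha)h(\alpha).$$
The formula holds for every compact oriented irreducible $3$-manifold with empty or incompressible toroidal boundary, other than the closed graph manifolds. In particular, it gives the simplicial volume of nonsplit links.

We also study the case of near equality in a closed hyperbolic manifold. The infimum is never attained, and the minimal surfaces representing any minimising sequence become totally geodesic in mean and equidistribute.
\end{abstract}

\maketitle

\section{Introduction}

What does the Thurston norm say about the volume of a $3$-manifold? More ambitiously, can the volume be computed from the complexity of norm-minimising surfaces? The norm of the manifold itself is certainly not enough, since a rational homology sphere has no classes to measure. However, the norm does bound the volume once it is paired with a growth rate. The model is the following theorem of Kojima and McShane.

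\begin{theorem}[\cite{KoM}]\label{thm: KM}
Let $M$ be the mapping torus of a pseudo-Anosov homeomorphism of a surface $F$ with stretch factor $\lambda$. Then $\vol(M)\le 3\pi\, x([F])\log\lambda$.
\end{theorem}

To our knowledge, the best constant here is unknown. In this article we pair the Thurston norm with a different growth rate, and obtain an inequality which is sharp \emph{for every manifold}.

A \emph{class over $M$} is a class $\alpha\in H_2(N,\partial N)$, where $N$ is any cover of $M$, possibly infinite-sheeted or disconnected. Let $x(\alpha)$ be its Thurston norm, and fix a compact surface $S\subset N$ representing it. If $g\in\pi_1(M)$ is represented by a loop $\gamma$, set
$$|g|=\sum_{\gamma'}|\gamma'\cdot S|,$$
where $\gamma'$ runs over the lifts of $\gamma$ to paths in $N$ and the dot is the algebraic intersection number. The \emph{growth rate} of $\alpha$ is
$$h(\alpha)=\limsup_{R\to\infty}\frac1R\log\#\{g\in\pi_1(M)\,:\,|g|\le R\}.$$
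It depends only on $\alpha$. Neither $x(\alpha)$ nor $h(\alpha)$ involves a metric on $M$. We write $\vol(M)$ for the sum of the volumes of the hyperbolic pieces of the JSJ decomposition, which is the simplicial volume of $M$ times the volume of a regular ideal tetrahedron.

\begin{theorem}\label{thm: main}
Let $M$ be a compact connected oriented irreducible $3$-manifold whose boundary is a (possibly empty) union of incompressible tori. If $M$ is not a closed graph manifold, then
$$\vol(M)=\frac{\pi}{2}\,\inf_\alpha\, x(\alpha)h(\alpha),$$
where $\alpha$ ranges over the classes over $M$ with finite growth rate.
\end{theorem}

The theorem applies to the exterior of every nonsplit link other than the unknot. It does not imply Theorem \ref{thm: KM}, because the class of a fibre has infinite growth rate in our sense.

Our starting point was the work of Cigna \cite{Cig}, who extracts the Thurston norm from the taut surfaces of a manifold and the hierarchies they begin \cite{Gab}. For closed hyperbolic manifolds, the taut surfaces in \emph{finite} covers already suffice for the volume. If $S$ is a connected taut surface in a finite cover of $M$, let $h(S)$ be the growth rate of its class in the cover with fundamental group $\pi_1(S)$.

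\begin{corollary}\label{cor: taut}
Let $M$ be a closed oriented hyperbolic $3$-manifold. Then $\vol(M)=\frac\pi2\inf x([S])h(S)$, where $S$ ranges over the connected taut surfaces with $h(S)<\infty$ in finite covers of $M$, and the norm is taken in the finite cover.
\end{corollary}

Theorem \ref{thm: main} resembles the theorem of Besson, Courtois and Gallot \cite{BCG}, which recovers the volume by minimising a normalised entropy over Riemannian metrics. There, the only minimiser is the hyperbolic metric. Our minimisation problem has no solution, but its minimising sequences are forced to find the hyperbolic geometry.

\begin{theorem}\label{thm: rigidity}
Let $M$ be a closed oriented hyperbolic $3$-manifold, and let $\alpha_n$ be classes over $M$ with $\frac\pi2x(\alpha_n)h(\alpha_n)\to\vol(M)$. Represent $\alpha_n$ by a closed immersed minimal surface $S_n$ with $|\chi(S_n)|=x(\alpha_n)$, and let $A$ be its second fundamental form. Then
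$$\frac1{\area(S_n)}\int_{S_n}|A|^2\longrightarrow0,$$
and the tangent planes of $S_n$ equidistribute in the bundle of $2$-planes of $M$. In particular, the infimum in Theorem \ref{thm: main} is not attained.
\end{theorem}

The inequality $\vol(M)\le\frac\pi2x(\alpha)h(\alpha)$ is proved along the following chain:
$$\boxed{\text{Thurston norm}}\longrightarrow\boxed{\text{area}}\longrightarrow\boxed{\text{crossings of a random geodesic}}\longrightarrow\boxed{\text{growth rate}}$$
For the reverse inequality we use nearly geodesic surfaces, on which no step of the chain loses much. In the presence of tori these surfaces have infinite growth rate, since they do not see translations along the tori. We repair this at negligible cost by means of a counting lemma in right-angled Artin groups.

Several ingredients come from earlier work. Bounding an entropy by the mean length of Liouville-random geodesics is an idea of Katok \cite{Kat}. Intersections between geodesics and surfaces are used to prove sharp entropy inequalities for Riemannian metrics by Marques and Neves \cite{MN}, and Han \cite[Theorem 1.11]{Han} compares the volume with the area of a filling surface. The nearly geodesic surfaces are those of Kahn--Markovi\'c \cite{KaM} and Kahn--Wright \cite{KW}. The closest predecessor is the work of Brody and Reyes \cite{BR}, who showed that such surfaces give cubulations approximating the metric of a closed hyperbolic $3$-manifold. Lemma \ref{lemma: count} is a local form of their result, with the scale factor made explicit. What is new here is the formula, its validity for all homology classes and across the JSJ decomposition, and the rigidity theorem.

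One input deserves a warning. When $M$ has a cusped hyperbolic piece, the sharpness of our inequality uses an equidistribution result from the preprint \cite{JV}. The inequality itself and all statements on closed hyperbolic manifolds are independent of it.

\medskip

\noindent\textbf{Structure of the paper.} Section \ref{sec: growth} sets up the growth rate, and Section \ref{sec: inequality} proves the inequality. In Section \ref{sec: surfaces} we prove sharpness for closed hyperbolic manifolds, along with Corollary \ref{cor: taut}. The general case occupies Section \ref{sec: tori}. Theorem \ref{thm: rigidity} is proved in Section \ref{sec: rigidity}.

\medskip

\noindent\textbf{Notation.} Throughout, $M$ is as in Theorem \ref{thm: main}, $\widetilde M$ is its universal cover, and $\Gamma=\pi_1(M)$. Homology has integer coefficients. The interior of a hyperbolic piece $X$ carries its complete metric. We write $\Gr(X)$ for its bundle of unoriented $2$-planes, and $\dist$ for the distance in $\Hy^3$. For a function $\ell\colon\Gamma\to\R$ we set $\gr(\ell)=\limsup_{R\to\infty}R^{-1}\log\#\{g:\ell(g)\le R\}$. The letter $C$ denotes constants that may change from line to line, and never depend on $g$ or $R$.

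\section{The Thurston norm and the growth rate}\label{sec: growth}

\begin{definition}[Thurston norm \cite{Thu}]
For a compact oriented surface $S$, let $\chi_-(S)$ be the sum of $|\chi|$ over the components of negative Euler characteristic. If $\alpha\in H_2(N,\partial N)$ is a class over $M$, then $x(\alpha)$ is the least value of $\chi_-$ on compact properly embedded oriented surfaces representing $\alpha$.
\end{definition}

\begin{definition}[Growth rate]
Let $z$ be a relative cycle representing $\alpha$. Take interior points $p,q\in\widetilde M$ whose images in $M$ avoid the image of $z$. Join them by a path in the interior and project it to a path $\gamma$ in $M$. Define
$$d_z(p,q)=\sum_{\gamma'}|\gamma'\cdot z|,$$
the sum being over all lifts of $\gamma$ to $N$. For a base point $o\in\widetilde M$, set $|g|_z=d_z(o,go)$ and $h(\alpha)=\gr(|\cdot|_z)$.
\end{definition}

By compactness, only finitely many lifts meet $z$. The function $d_z$ does not depend on the path, and it is a $\Gamma$-invariant pseudo-metric.

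\begin{lemma}
Changing $z$ or $o$ changes $|g|_z$ by a bounded amount. Hence $h(\alpha)$ is well defined, and $h(k\alpha)=h(\alpha)/k$ for every integer $k\ge1$.
\end{lemma}

\begin{proof}
For the base point, this is the triangle inequality. Suppose that $z-z'=\partial w$ modulo chains in $\partial N$. Up to sign, $\gamma'\cdot z-\gamma'\cdot z'$ is the difference of the local degrees of $w$ at the endpoints of $\gamma'$. These endpoints lie in the fibre over the base point of $M$, and $w$ has nonzero degree at only finitely many points of that fibre.
\end{proof}

We write $|g|_\alpha$ once a representative has been fixed.

\begin{example}[Walls]\label{ex: walls}
Let $\Sigma$ be a closed connected oriented surface of positive genus, mapped $\pi_1$-injectively to the interior of $M$. Suppose that its lift to $\widetilde M/\pi_1(\Sigma)$ is an embedding, and call $\alpha_\Sigma$ the class of this lift. Its preimage in $\widetilde M$ is a plane. The translates of this plane, indexed by $\Gamma/\pi_1(\Sigma)$, are the \emph{walls} of $\Sigma$. Then $x(\alpha_\Sigma)\le|\chi(\Sigma)|$, and $|g|_{\alpha_\Sigma}$ is the number of walls separating $o$ from $go$.
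\end{example}

\begin{remark}[Weighted classes]\label{rem: weights}
It is convenient to allow formal sums $\alpha=\sum t_j\alpha_j$ with real weights $t_j>0$. We set
$$x(\alpha)=\sum t_jx(\alpha_j),\qquad |g|_\alpha=\sum t_j|g|_{\alpha_j},\qquad h(\alpha)=\gr(|\cdot|_\alpha).$$
This does not change the infimum in Theorem \ref{thm: main}. Indeed, for large $Q$, take $\lceil Qt_j\rceil$ disjoint copies of the cover carrying $\alpha_j$. The union of these covers carries a class of norm $Qx(\alpha)+O(1)$ and growth rate at most $h(\alpha)/Q$.
\end{remark}

\section{The volume inequality}\label{sec: inequality}

The aim of this section is one half of Theorem \ref{thm: main}.

\begin{proposition}\label{prop: inequality}
Every class $\alpha$ over $M$ with $h(\alpha)<\infty$ satisfies $\vol(M)\le\frac\pi2x(\alpha)h(\alpha)$.
\end{proposition}

\subsection{Area and growth}
Suppose for now that $M$ is hyperbolic, and work in the interiors of $M$ and $N$. Fix disjoint horoball neighbourhoods of the cusps which miss the base point, and let $\mc C\subset N$ be their preimage. We regard $\alpha$ as a class in $H_2(N,\mc C)$.

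A \emph{geometric representative} of $\alpha$ is either a closed immersed surface representing $\alpha$, or a cycle $z=z_0+z_\infty$ of the following kind. The chain $z_0$ is a finite sum of compact geodesic triangles representing $\alpha$ relative to $\mc C$, and $z_\infty$ is a finite sum of geodesic triangles in $\mc C$, each with an ideal vertex at a cusp. The pseudo-metric $d_z$ is defined as before. It computes $h(\alpha)$, because based loops can be chosen to avoid the cusps. Area is counted with multiplicity.

\begin{lemma}\label{lemma: area}
If $z$ is a geometric representative of $\alpha$ and $h(\alpha)<\infty$, then $h(\alpha)\area(z)\ge4\vol(M)$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the Liouville probability measure on $T^1M$, and let $c_T(v)$ count the intersections of the geodesic segment $\gamma_v[0,T]$ with the image of $z$, with multiplicity. The mean of $|\cos\theta|$ over the unit sphere is $1/2$. Hence the Crofton formula \cite{San} reads
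\begin{equation}\label{eq: crofton}
\int c_T\,d\lambda=\kappa T,\qquad\text{where }\kappa=\frac{\area(z)}{2\vol(M)}.
\end{equation}
Fix $\kappa'>\kappa$. By Markov's inequality, $c_T\le\kappa'T$ on a set of measure at least $\varepsilon=1-\kappa/\kappa'$.

Choose a subset $K$ of a fundamental domain in $\Hy^3$, of volume at least $(1-\varepsilon/4)\vol(M)$, on which both $\dist(o,\cdot)$ and $d_z(o,\cdot)$ are bounded by some number $B$. Lift each $v$ to this fundamental domain. Since $\lambda$ is invariant under the geodesic flow, the vectors satisfying
$$\gamma_v(0)\in K,\qquad\gamma_v(T)\in\Gamma K,\qquad c_T(v)\le\kappa'T$$
have measure at least $\varepsilon/2$. Almost every segment is transverse to $z$, and then $d_z(\gamma_v(0),\gamma_v(T))\le c_T(v)$. So if such a segment ends in $gK$, we have $|g|_z\le\kappa'T+2B$.

Each set $gK$ lies in a ball of radius $B$. The segments of length $T$ that start in $K$ and end in a given $gK$ therefore have measure at most $Ce^{-2T}$. It follows that at least $\varepsilon e^{2T}/2C$ elements satisfy $|g|_z\le\kappa'T+2B$. Thus $h(\alpha)\ge2/\kappa'$ for every $\kappa'>\kappa$.
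\end{proof}

The next lemma is the usual straightening argument of Thurston.

\begin{lemma}\label{lemma: straighten}
For each $k\ge1$, the class $k\alpha$ has a geometric representative of area at most $2\pi k\,x(\alpha)+C$, with $C$ independent of $k$.
\end{lemma}

\begin{proof}
Take a norm-minimising surface for $\alpha$ and discard its spheres and disks, which are null-homologous. Let $S$ be a remaining component. Recall that the area of a hyperbolic triangle is at most $\pi$, and at most the length of any side.

If $S$ is closed, it has a connected cover of degree $k$. This cover has a one-vertex triangulation with $2k|\chi(S)|+2$ triangles, which we straighten.

If $S$ has $b>0$ boundary components, triangulate it with one vertex on each of them and no other vertices. There are $2|\chi(S)|+b$ triangles, and $b$ of them have a side on $\partial S$. Push the vertices deep into the cusps and straighten. As horoballs are convex, this preserves the class relative to $\mc C$. The boundary edges become as short as we like. Cone each of them to its cusp. The resulting cycle can be made to have area at most $2\pi|\chi(S)|+1/k$, and we take $k$ copies of it.
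\end{proof}

\subsection{Torus decompositions}

\begin{proof}[Proof of Proposition \ref{prop: inequality}]
\underline{Case 1: $M$ is hyperbolic.} Lemmas \ref{lemma: area} and \ref{lemma: straighten} give
$$4\vol(M)\le\frac{h(\alpha)}k\,\big(2\pi k\,x(\alpha)+C\big),$$
and we let $k\to\infty$.

\medskip

\underline{Case 2: general case.} Let $X_i$ be the hyperbolic pieces of $M$, and let $\alpha_i$ be the restriction of $\alpha$ to the preimage of $X_i$. Since $\pi_1(X_i)$ injects in $\Gamma$, we have $h(\alpha_i)\le h(\alpha)$.

Let $\mc T\subset N$ be the preimage of the JSJ tori. Choose a norm-minimising surface $S$ that meets $\mc T$ transversely in as few circles as possible. If one of the circles bounded a disk in $S$, it would also bound a disk in $\mc T$. Surgery along an innermost disk in $\mc T$ would then remove a circle without increasing $\chi_-$. Hence cutting $S$ along $\mc T$ creates no disks, and $\sum x(\alpha_i)\le x(\alpha)$. Summing Case 1 over the pieces proves the proposition.
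\end{proof}

\begin{example}
Let $\Gamma$ be a torsion-free orientation-preserving subgroup of index $k$ in the reflection group of the right-angled dodecahedron. The mirrors project to totally geodesic surfaces of total area $3\pi k$. Replace the one-sided ones by their double covers, with weight $1/2$. We obtain a weighted class of norm at most $3k/2$, for which $|g|$ is the word length in the reflection group. Its growth rate is $\log(4+\sqrt{15})$. Proposition \ref{prop: inequality} gives $\vol(M)<4.87k$, while the true volume is about $4.31k$.
\end{example}

\section{Nearly geodesic surfaces}\label{sec: surfaces}

In this section, $X$ is an oriented hyperbolic $3$-manifold of finite volume. We rely on the following theorem.

\begin{theorem}[Equidistribution]\label{thm: equi}
There are $\pi_1$-injective minimal immersions $\Sigma_n\to X$ of closed connected oriented surfaces with the following properties. Their principal curvatures tend uniformly to zero. Their normalised area measures on $\Gr(X)$ converge to the normalised Haar measure, when tested against compactly supported continuous functions.
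\end{theorem}

For closed $X$, see \cite[Proposition 6.1]{LN} or \cite[Theorem 1.1]{AlA}, which follow Labourie \cite{Lab}. For cusped $X$, see \cite[Propositions 2.1 and 2.4]{JV}. These sources give surfaces whose quasi-Fuchsian constants tend to one, and the curvature bound is then due to Seppi \cite{Sep}.

Set $\kappa_n=\area(\Sigma_n)/2\vol(X)$. By the Gauss equation and the Gauss--Bonnet theorem, the ratio $\area(\Sigma_n)/2\pi|\chi(\Sigma_n)|$ tends to one. Equivalently,
\begin{equation}\label{eq: kappa}
\frac{|\chi(\Sigma_n)|}{\kappa_n}\longrightarrow\frac{\vol(X)}\pi.
\end{equation}

A complete connected surface immersed in $\Hy^3$ with principal curvatures bounded in absolute value by $\varepsilon<1$ is a properly embedded plane, and its normal exponential map is a diffeomorphism \cite{Eps,Uhl}. We call it an \emph{$\varepsilon$-plane}. In particular, Example \ref{ex: walls} applies to $\Sigma_n$ for large $n$.

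\begin{lemma}\label{lemma: once}
If a geodesic crosses an $\varepsilon$-plane $P$ at an angle $\theta$ with $\sin\theta>\varepsilon$, then it meets $P$ nowhere else.
\end{lemma}

\begin{proof}
Write $\varepsilon=\tanh\delta$. Let $r(t)$ be the signed distance to $P$ along the geodesic, with $r(0)=0$ and $r'(0)=\sin\theta$. The equidistant surface at signed distance $r$ has principal curvatures at least $\tanh(r-\delta)$. Hence $r''\ge(1-r'^2)\tanh(r-\delta)$, which means that $y=\sinh(r-\delta)$ satisfies $y''\ge y$. For $t>0$ we get
$$y(t)\ge-\sinh\delta\cosh t+\cosh\delta\sin\theta\sinh t>-e^{-t}\sinh\delta\ge-\sinh\delta,$$
so that $r(t)>0$. The case $t<0$ is symmetric.
\end{proof}

\begin{lemma}\label{lemma: count}
Let $K\subset X$ be compact and let $0<\delta<1$. The following holds for all large $n$. Every geodesic segment $\sigma\subset\Hy^3$ of length one that projects into $K$ is crossed transversely, at interior points, by at least $(1-\delta)\kappa_n$ walls of $\Sigma_n$ which meet the line extending $\sigma$ only once.
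\end{lemma}

\begin{proof}
Give $\Gr(\Hy^3)$ the product of the volume with the uniform probability measure on the fibres. Integrating over $\Gr(\Hy^3)$ is the same as integrating over each totally geodesic plane $\Pi$ and then against an invariant measure $d\Pi$. By the Crofton formula, the planes meeting $\sigma$ have measure $1/2$.

Choose a continuous function $b$ on the space of planes, with values in $[0,1]$ and integral at least $(1-\delta/3)/2$. We take it compactly supported among the planes that cross the interior of $\sigma$ transversely. Choose a continuous compactly supported function $\phi\ge0$ such that $\phi(\dist(\cdot,y_0))$ has integral one on $\Hy^2$. Define a compactly supported continuous function on $\Gr(\Hy^3)$ by
$$F_\sigma(y,T_y\Pi)=b(\Pi)\,\phi\big(\dist(y,\Pi\cap\sigma)\big).$$
We make these choices for one segment and transport them to the others by isometries.

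We claim that the following holds if $\varepsilon$ is small. Every $\varepsilon$-plane $P$ on whose tangent planes $F_\sigma$ is not identically zero crosses the interior of $\sigma$ at an angle with sine greater than $\varepsilon$, and satisfies $\int_PF_\sigma\le1+\delta/3$. Indeed, take a sequence of such planes $P_j$ with $\varepsilon_j\to0$. Their intrinsic geodesics have curvature at most $\varepsilon_j$ in $\Hy^3$, so the $P_j$ are uniformly bi-Lipschitz embedded. A subsequence therefore converges, in $C^1$ on compact sets and with multiplicity one, to a plane $\Pi$ in the support of $b$. This plane crosses $\sigma$ transversely, and $\int_\Pi F_\sigma=b(\Pi)\le1$. The claim follows.

Let $\overline F_\sigma$ be the function on $\Gr(X)$ obtained by summing the translates of $F_\sigma$. As $\sigma$ varies over $K$, these functions are uniformly bounded, equicontinuous, and supported in a common compact set. By Theorem \ref{thm: equi}, for large $n$ and all such $\sigma$,
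$$\sum_{\text{walls }P}\int_PF_\sigma=\int_{\Sigma_n}\overline F_\sigma\ge(1-\delta/2)\kappa_n.$$
By the claim, at least $(1-\delta)\kappa_n$ walls contribute to the sum, and Lemma \ref{lemma: once} applies to each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main} for closed hyperbolic $M$]
Apply Lemma \ref{lemma: count} with $K=M$ to consecutive unit segments of $[o,go]$. Different segments give different walls, and all these walls separate $o$ from $go$. So
$$|g|_{\alpha_{\Sigma_n}}\ge(1-\delta)\kappa_n\big(\dist(o,go)-1\big).$$
The function $\dist(o,go)$ has growth rate $2$, so $h(\alpha_{\Sigma_n})\le2/(1-\delta)\kappa_n$ for large $n$. By \eqref{eq: kappa} and Proposition \ref{prop: inequality}, we conclude that $|\chi(\Sigma_n)|\,h(\alpha_{\Sigma_n})\to2\vol(M)/\pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: taut}]
A taut surface $S$ is incompressible, and $x(\alpha_S)\le|\chi(S)|=x([S])$. So one inequality follows from Proposition \ref{prop: inequality}. For the other, it suffices to embed $\Sigma_n$ as a taut surface in a finite cover.

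The group $\pi_1(\Sigma_n)$ is quasiconvex, hence separable and a retract of a finite-index subgroup of $\Gamma$ \cite{Ago,HW}. By Scott's criterion \cite{Sco}, $\Sigma_n$ embeds in a finite cover which retracts onto it up to homotopy. Every homologous surface in this cover maps to $\Sigma_n$ with degree one, and so has $\chi_-\ge|\chi(\Sigma_n)|$.
\end{proof}

\section{Manifolds with cusps and tori}\label{sec: tori}

When $M$ has cusps or JSJ tori, the walls of closed surfaces in its pieces determine a loop only up to inserting elements of certain abelian subgroups. The following language records this ambiguity.

\begin{definition}[Alphabets and templates]
An \emph{alphabet} in a group is a finite union of cosets of abelian subgroups, containing the identity. Its elements are \emph{letters}. A \emph{template} of length $m$ is a sequence of $m$ entries, each of which is a letter or a blank. It \emph{matches} $g$ if the blanks can be filled with letters so that the product of the entries is $g$.
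\end{definition}

\subsection{Filling in the blanks}
We show that a single auxiliary class leaves few ways of filling a template with few blanks.

\begin{proposition}\label{prop: blanks}
There is a class $\alpha_0$ over $M$ with the following property. For every alphabet in $\Gamma$ there is $D\ge1$ such that a template of length $m$ with $k$ blanks matches at most
\begin{equation}\label{eq: blanks}
\Big[D\Big(1+\frac{m+R}{k+1}\Big)\Big]^{D(k+1)}
\end{equation}
elements with $|g|_{\alpha_0}\le R$.
\end{proposition}

Notice that \eqref{eq: blanks} is increasing in $m$, $R$ and $k$.

We first recall some facts on a right-angled Artin group $G$ with $d$ generators and word length $\|\cdot\|$. A product is \emph{reduced} if its length is the sum of the lengths of its terms. We call $b$ a \emph{factor} of $a$ if there is a reduced product $a=a'ba''$.

Two reduced words for the same element differ by swaps of adjacent commuting generators. Consider the partial order on the positions of a reduced word generated by the following rule: a position lies below a later one if their generators are equal or do not commute. The factors are obtained by keeping the positions in $J\setminus I$, where $I\subset J$ are downward closed sets. This has two consequences.

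\begin{itemize}
\item[(i)] Every factor of a reduced product $a_1\cdots a_m$ is a reduced product $c_1\cdots c_m$, where $c_j$ is a factor of $a_j$. Among the occurrences of any one generator, those that are kept are consecutive.
\item[(ii)] Every product $a_1\cdots a_m$ equals a reduced product $b_1\cdots b_m$, where $b_j$ is a factor of $a_j$.
\end{itemize}
For (ii), note that any two elements have reduced expressions $a=a'c$ and $b=c^{-1}b'$ such that $a'b'$ is reduced. Then use (i) and induction on $m$.

\begin{lemma}\label{lemma: raag}
For every alphabet in $G$ there is $D$ such that \eqref{eq: blanks} bounds the number of elements with $\|g\|\le R$ matched by a template of length $m$ with $k$ blanks.
\end{lemma}

\begin{proof}
\underline{Factors of letters.} We claim that the number of elements of length at most $r$ that are factors of some letter is bounded by a polynomial $Q(r)$.

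By Servatius' centraliser theorem \cite{Ser} and induction on $d$, every abelian subgroup of $G$ is conjugate into a product $\langle w_1\rangle\times\dots\times\langle w_e\rangle$. Here each $w_i$ is cyclically reduced, and the generators occurring in it span a connected subgraph of the non-commutation graph. Hence every letter has the form $uw_1^{n_1}\cdots w_e^{n_e}u'$, with finitely many possibilities for $(u,w_1,\dots,w_e,u')$. By (i) and (ii), it is enough to count the factors of the positive powers of a single word $w=w_i^{\pm1}$.

The word $w^n$ is reduced. By connectedness, every position in its $j$-th copy of $w$ lies below every position in the $(j+d)$-th copy. A downward closed set therefore represents a power of $w$ times an element of length at most $d\|w\|$. So each factor has the form $v^{-1}w^jv'$ with $v$ and $v'$ of bounded length. Only $O(r+1)$ such elements have length at most $r$, and the claim follows.

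\medskip

\underline{Factors of a fixed product of letters.} Let $a$ be a product of $q$ given letters. By (ii), write it as a reduced product $b_1\cdots b_q$ of factors of letters. Let $c=c_1\cdots c_q$ be a factor of $a$ as in (i), of length at most $r$. For each generator occurring in $c$, record the first and the last index $j$ such that it occurs in $c_j$. There are at most $(q+1)^{2d}$ possible records.

If an index $j$ is not recorded, then each generator keeps either all or none of its occurrences in $b_j$, and the record says which. So the record determines $c_j$. For each of the at most $2d$ recorded indices, there are at most $Q(r)$ possibilities for $c_j$. Thus $a$ has at most $(q+1)^{2d}Q(r)^{2d}$ factors of length at most $r$.

\medskip

\underline{Conclusion.} Split the template into $l=2k+1$ terms, namely its blanks and the (possibly empty) runs of letters around them. Let $q_i$ be the number of entries in the $i$-th term. By (ii), a matched element with $\|g\|\le R$ is a product of factors of the filled terms, whose lengths $r_i$ have sum at most $R$. There is a constant $D_1$ such that, given $r_i$, the $i$-th factor has at most $[D_1(q_i+1)(r_i+1)]^{D_1}$ possible values. This comes from the first step for a blank, and from the second for a run.

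By the inequality of arithmetic and geometric means,
$$\prod(q_i+1)\le(1+m/l)^l\qquad\text{and}\qquad\prod(r_i+1)\le(1+R/l)^l.$$
The number of sequences $(r_i)$ is at most $[e(1+R/l)]^l$. Multiplying these bounds gives \eqref{eq: blanks}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: blanks}]
As $M$ is not a closed graph manifold, $\Gamma$ is virtually special \cite{Ago,Liu,PW14,PW18,Wis}. So there is a finite cover $M'$ whose group $\Gamma'$ has an embedding $\iota$ into a finitely generated right-angled Artin group $G$ \cite{HW}. Realise $\iota$ by a based map from $M'$ to the Salvetti complex $Y$ of $G$.

For a generator $s$, let $Y_s$ be the cover of $Y$ corresponding to the hyperplane dual to $s$. This hyperplane lifts to a compact two-sided hyperplane of $Y_s$, which defines a compactly supported class in $H^1(Y_s)$. Pull the cover back to a cover $N_s$ of $M'$. The map $N_s\to Y_s$ is proper, so the class pulls back to $H^1_c(N_s)\cong H_2(N_s,\partial N_s)$. Let $\alpha_0$ be the union of these classes over all $s$.

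For $g\in\Gamma'$, the lifts to $N_s$ that start over the base point of $M'$ correspond to the hyperplanes of type $s$ in $\widetilde Y$. With the representative pulled back from the hyperplane, a lift contributes one to $|g|_{\alpha_0}$ if its hyperplane separates $1$ from $\iota(g)$. Hence $|g|_{\alpha_0}\ge\|\iota(g)\|$.

Now fix an alphabet $\mc A\subset\Gamma$ and a set $U\ni1$ of representatives for $\Gamma'\backslash\Gamma$. Given a product of letters $g=a_1\cdots a_m$, let $u_j\in U$ represent $\Gamma'a_1\cdots a_j$, and let $u_0=1$. Then
$$gu_m^{-1}=\prod_{j=1}^mu_{j-1}a_ju_j^{-1}.$$
The terms lie in the alphabet $U\mc AU^{-1}\cap\Gamma'$ of $\Gamma'$, and $\|\iota(gu_m^{-1})\|\le|g|_{\alpha_0}+C$. For a fixed template, all the $u_j$ are determined by those at the $k$ blanks. So the template gives rise to at most $|U|^k$ templates in $G$, each with a specified $u_m$. Apply Lemma \ref{lemma: raag} to each of them and enlarge $D$.
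\end{proof}

\subsection{The pieces}

\begin{lemma}\label{lemma: pieces}
Let $X$ be a JSJ piece of $M$. There is an alphabet in $\pi_1(X)$ with the following property. For every $0<\eta<1$ there are a weighted class $\beta$ over $X$, made of classes as in Example \ref{ex: walls}, and a constant $C$ such that:
\begin{itemize}
\item[(a)] $x(\beta)\le(1+\eta)\vol(X)/\pi$;
\item[(b)] for each $R\ge0$, there is a family of at most $Ce^{(2+\eta)R}$ templates which together match all elements with $|g|_\beta\le R$. Each has length at most $2R+C$ and at most $\eta R+C$ blanks.
\end{itemize}
\end{lemma}

\begin{proof}
\underline{Case 1: $X$ is hyperbolic.} Fix an invariant family of disjoint open horoballs over the cusps, missing $o$. The \emph{height} of a point is its distance from the complement of the horoballs. Choose $\Delta$ so that each point of height zero is within $\Delta$ of the orbit of $o$. The alphabet consists of the elements $g$ such that $\dist(o,go)\le2\Delta+1$, or such that $o$ and $go$ are both within $\Delta+1$ of a common horoball. This is a finite set together with finitely many cosets of cusp subgroups.

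Fix a small $\delta>0$, and then a large $H>1$. Take $\beta=\alpha_{\Sigma_n}/\kappa_n$, where $n$ is so large that Lemma \ref{lemma: count} applies to the points of height at most $H$. By \eqref{eq: kappa}, we can also arrange (a).

Given $g$, divide $[o,go]$ into \emph{steps} as follows. Starting at height zero, travel distance one, and then continue until the height is zero. Stop upon reaching $go$. Call a step \emph{deep} if it rises above height $H$. By the convexity of horoballs, it then does so along a single interval. Let $k$ be the number of deep steps, and let $T$ be the length of the part of $[o,go]$ at height at most $H$. There are at most $T+1$ steps, and $k\le T/2H$.

The part at height at most $H$ has $k+1$ components. It thus contains at least $T-k-1$ unit segments with disjoint interiors, and Lemma \ref{lemma: count} gives $|g|_\beta\ge(1-\delta)(T-k-1)$. If $2H\ge1/\delta$ and $|g|_\beta\le R$, it follows that
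$$T\le T_R:=(1-\delta)^{-2}R+2.$$

Move the endpoints of the steps to orbit points within distance $\Delta$, keeping $o$ and $go$ fixed. This writes $g$ as a product of letters, one for each step. Replace the letters of the deep steps by blanks. The products $g_0,\dots,g_k$ of the remaining runs satisfy
$$\sum_i\dist(o,g_io)\le T_R+2\Delta(k+1).$$
Respell each $g_i$ by a fixed shortest product of letters, so that the template is determined by $(g_0,\dots,g_k)$. Put $s=2+\delta$ and $Z=\sum_ge^{-s\dist(o,go)}$, which is finite. The number of templates is then at most
$$\sum_{k\le T_R/2H}e^{sT_R}\big(e^{2s\Delta}Z\big)^{k+1}.$$
If $H$ is large in terms of $\delta$, this is at most $Ce^{(2+2\delta)T_R}$. So (b) holds when $\delta$ is small in terms of $\eta$.

\medskip

\underline{Case 2: $X$ is Seifert fibred.} If $\pi_1(X)$ is virtually abelian, take the whole group as the alphabet, and let $\beta$ be empty. A single blank matches everything.

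Otherwise, give the base orbifold a hyperbolic metric of finite area. Choose finitely many closed geodesics whose lifts cut $\Hy^2$ into regions with finite or virtually cyclic stabilisers. For instance, project a filling family from a finite cover which is a surface. The group $\pi_1(X)$ acts on the graph dual to these lines with finitely many orbits of edges and virtually abelian vertex stabilisers. The distance between two vertices is the number of lines separating them.

Let $v$ be the vertex below $o$. Take as alphabet the stabilisers of representatives of the vertex orbits, including $v$, together with one connecting element for each orbit of oriented edges. Following an edge path of length $q$ from $v$ to $gv$ writes $g$ as a product of at most $3q+1$ letters.

Over each orbit of lines there is an immersed vertical torus whose walls are the vertical planes over these lines. The sum $\beta_0$ of the classes of these tori has norm zero, and $|g|_{\beta_0}$ is at least the distance from $v$ to $gv$. Take $\beta=(3/\eta)\beta_0$. A single template of $\lfloor\eta R\rfloor+1$ blanks matches all elements with $|g|_\beta\le R$.
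\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Proposition \ref{prop: inequality} and Remark \ref{rem: weights}, it remains to find weighted classes of finite growth rate for which $x(\alpha)h(\alpha)$ is at most $2\vol(M)/\pi$ up to an arbitrarily small error.

Choose a base point in each piece, and an arc between base points across each JSJ torus. This presents $\Gamma$ as the fundamental group of a graph of groups. Let $\mc A\subset\Gamma$ consist of the alphabets of Lemma \ref{lemma: pieces}, the stable letters and their inverses. Let $\alpha_0$ and $D$ be given by Proposition \ref{prop: blanks}.

Fix $0<\eta<1$. For each piece $X$, take the class $\beta_X$ of Lemma \ref{lemma: pieces}. Its surfaces are closed, so they also define a weighted class over $M$, of no larger norm, for which we use the same name. Let $\tau$ be the sum of the classes $\alpha_T$ over the JSJ tori $T$. For a large weight $W$, set
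$$\beta=\sum_X\beta_X+W\tau.$$
Since $x(\tau)=0$, we have $x(\beta)\le(1+\eta)\vol(M)/\pi$.

\medskip

\underline{Templates for $\beta$.} Write $g$ in reduced form $a_0t_1a_1\cdots t_qa_q$. Here $a_j$ lies in the group of a piece $X_j$, and $t_j$ is the (possibly trivial) stable letter of the $j$-th torus crossed. The corresponding path in $\widetilde M$ crosses $q$ walls of $\tau$, once each, and visits $q+1$ distinct lifted pieces. A wall inside the $j$-th lifted piece meets only the part of the path in that piece. This part is a lift of $a_j$, extended by at most two of our finitely many half-arcs. Therefore
$$|g|_\beta\ge\sum_{j=0}^q|a_j|_{\beta_{X_j}}-C_1(q+1)+Wq,$$
with $C_1$ independent of $W$. Suppose that $W\ge2(C_1+1)$ and $|g|_\beta\le R$. The integers $R_j=\lceil|a_j|_{\beta_{X_j}}\rceil$ then satisfy
$$\sum_jR_j\le R+W\qquad\text{and}\qquad q+1\le2(R+W)/W.$$

Concatenate templates for the $a_j$, given by Lemma \ref{lemma: pieces}, with the letters $t_j$. The number of choices for $q$, the sequence of tori and the integers $R_j$ has exponential rate $O(W^{-1}\log W)$ in $R$. For each choice we get at most $C^{q+1}e^{(2+\eta)(R+W)}$ templates, with $C$ independent of $W$. Now fix $W$ large enough. Then all elements with $|g|_\beta\le R$ are matched by a family of at most $Ce^{(2+2\eta)R}$ templates, each with length at most $3R+C$ and at most $2\eta R+C$ blanks.

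\medskip

\underline{Adding the auxiliary class.} Let $\alpha=\beta+\varepsilon\alpha_0$, with $\varepsilon>0$. If $|g|_\alpha\le R$, then $g$ is matched by one of these templates and $|g|_{\alpha_0}\le R/\varepsilon$. By Proposition \ref{prop: blanks},
$$h(\alpha)\le2+2\eta+2D\eta\log\Big[D\Big(1+\frac{3+1/\varepsilon}{2\eta}\Big)\Big].$$
On the other hand, $x(\alpha)\le(1+\eta)\vol(M)/\pi+\varepsilon x(\alpha_0)$. Neither $D$ nor $\alpha_0$ depends on $\eta$ or $\varepsilon$. Letting first $\eta\to0$ and then $\varepsilon\to0$ completes the proof.
\end{proof}

\section{Minimising sequences equidistribute}\label{sec: rigidity}

Let $M$ be closed and hyperbolic. The surfaces in Theorem \ref{thm: rigidity} always exist. Indeed, after compressing and discarding spheres, a norm-minimising surface has $\pi_1$-injective components of genus at least two. Each is homotopic in $M$ to a minimal immersion \cite{SU,SY}, and the homotopy lifts to the cover.

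We need the following result of Cantrell and Tanaka.

\begin{theorem}[{\cite[Theorem 1.2]{CT}}]\label{thm: CT}
Let $d$ and $d_*$ be left-invariant hyperbolic metrics on a non-elementary hyperbolic group, both quasi-isometric to a word metric. Let $B_r$ be the $d$-ball of radius $r$ about the identity. Then
$$\lim_{r\to\infty}\frac1{\#B_r}\sum_{g\in B_r}\frac{d_*(1,g)}r\ \ge\ \frac{\gr(d)}{\gr(d_*)}.$$
Equality holds if and only if $d_*-cd$ is bounded for some $c>0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm: rigidity}]
Put $\kappa_n=\area(S_n)/2\vol(M)$. The Gauss equation and the Gauss--Bonnet theorem give
$$2\pi x(\alpha_n)=\area(S_n)+\tfrac12\int_{S_n}|A|^2.$$
By Lemma \ref{lemma: area}, we have $2\le h(\alpha_n)\kappa_n\le\pi h(\alpha_n)x(\alpha_n)/\vol(M)$, and the last term tends to $2$. This proves the statement on $A$, and shows that $h(\alpha_n)\kappa_n\to2$.

\medskip

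\underline{The limiting measure.} Pass to any subsequence along which the normalised area measures $\nu_n$ on $\Gr(M)$ converge, say to $\nu$. We must show that $\nu$ is the Haar measure.

Lift $\nu_n$ to the oriented frames whose first two vectors are tangent to $S_n$. The lift is invariant under rotations of the tangent plane, and comes from a measure invariant under the geodesic flow of $S_n$. The generator of this flow differs from that of the frame flow of $M$ by $O(|A|)$. As $|A|\to0$ in mean, the limit is invariant under $\mathrm{PSL}_2(\R)$. By Ratner's theorem \cite{Rat}, $\nu$ is a countable convex combination of the Haar measure and the area measures of closed totally geodesic surfaces (compare \cite[Section 2]{AlA}).

Consequently, the lift of $2\vol(M)\nu$ to $\Gr(\Hy^3)$ is the integral of the area measures of totally geodesic planes against a locally finite $\Gamma$-invariant measure $\xi$. This measure is a multiple of $d\Pi$ plus countably many atoms. We have to rule out the atoms. Call a point \emph{generic} if it lies on no atom, and choose $o$ generic and away from all the $S_n$. Define
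$$d_\xi(p,q)=\xi\{\Pi:\Pi\text{ strictly separates }p\text{ from }q\}.$$
This function is superadditive along geodesics, and additive when the subdivision point is generic. It is continuous at pairs of generic points. By cocompactness, moving $p$ and $q$ a bounded distance changes it by a bounded amount. Finally, by \eqref{eq: crofton}, its Liouville average over segments of length $T$ is $T$.

\medskip

\underline{The growth of $d_\xi$.} Let $d_n$ be the pseudo-metric defined by $S_n$, and let $\rho$ be a smooth probability density supported near $o$. Set
$$D_n(g)=\frac1{\kappa_n}\iint\rho(p)\rho(q)\,d_n(p,gq)\,dp\,dq.$$
This function is subadditive on $\Gamma$. For fixed $n$, it is within a bounded amount of $|g|_{\alpha_n}/\kappa_n$, so $\gr(D_n)=h(\alpha_n)\kappa_n$.

We bound $d_n(p,gq)$ by the number of intersections of $[p,gq]$ with the preimage of $S_n$. By the Crofton formula, the average of this number is the integral over that preimage of a compactly supported continuous function on $\Gr(\Hy^3)$, which depends only on $\rho$ and $g$. Hence, for each $g$,
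$$\limsup_nD_n(g)\le\iint\rho(p)\rho(q)\,d_\xi(p,gq)\,dp\,dq\le d_\xi(o,go)+C.$$
Fix $L$ and cut $[o,go]$ into at most $\dist(o,go)/L+1$ segments of length at most $L$. Moving their endpoints to nearby orbit points writes $g$ as a product of elements of a fixed finite set. So, for all large $n$ and all $g$,
$$D_n(g)\le d_\xi(o,go)+C\big(\dist(o,go)/L+1\big),$$
with $C$ independent of $L$. Regard $d_\xi$ and $d=\dist$ as functions on the orbit of $o$. We have shown that $\gr(d_\xi+\eta d)\le2$ for every $\eta>0$. As $\gr(d)=2$, the Cauchy--Schwarz inequality applied to the Poincar\'e series gives $\gr(d_\xi+(1+\eta)d)\le1$. Letting $\eta\to0$, the metric $d_*=d_\xi+d$ satisfies $\gr(d_*)\le1$.

\medskip

\underline{Comparison with the hyperbolic metric.} The metric $d_*$ is bi-Lipschitz to $d$, and it is additive along hyperbolic geodesics up to a bounded error. It is therefore roughly geodesic and hyperbolic, and Theorem \ref{thm: CT} applies.

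By the ergodic theorem, $d_\xi(\gamma_v(0),\gamma_v(T))/T\to1$ for almost every $v$. Fix $\varepsilon>0$ and a small ball about $o$. Using polar coordinates, we see that the pairs $(p,q)$ with $p$ in this ball, $\dist(p,q)\le r+C$ and $d_\xi(p,q)\ge(1+\varepsilon)r$ have volume $o(e^{2r})$. Since $\#B_r$ is comparable to $e^{2r}$, the proportion of $g\in B_r$ with $d_\xi(o,go)\ge(1+2\varepsilon)r$ tends to zero. So the limit in Theorem \ref{thm: CT} is at most $2$.

As $\gr(d)/\gr(d_*)\ge2$, equality holds there, and $c=2$. We conclude that
$$E(p,q)=d_\xi(p,q)-\dist(p,q)$$
is bounded on $\Hy^3\times\Hy^3$.

\medskip

\underline{There are no atoms.} Define a bounded function on $T^1M$ by $V(v)=\liminf_{s\to\infty}E(\gamma_v(-s),\gamma_v(0))$. If $\gamma_v(0)$ is generic and $t>0$, additivity gives
$$E(\gamma_v(0),\gamma_v(t))=V(\dot\gamma_v(t))-V(v).$$
Let $E_0$ be the essential infimum of $V$ minus its essential supremum. Then $E\ge E_0$ almost everywhere, and by continuity at all pairs of generic points. By ergodicity, almost every geodesic $\gamma$ has the following property: there are generic points $\gamma(-s)$ and $\gamma(t)$, with $s$ and $t$ arbitrarily large, at which $E$ is arbitrarily close to $E_0$. Call such a geodesic \emph{typical}.

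Suppose that $\Pi$ is an atom of mass $w>0$. By Fubini's theorem, there is a point $y\in\Pi$ such that almost every geodesic through $y$ is typical. Take two typical geodesics through $y$ which make a small angle $\theta$ with each other and cross $\Pi$ in opposite directions. Choose distant generic points $p,q$ on the first and $p',q'$ on the second, before and after $y$ respectively, such that $E(p,q)$ and $E(p',q')$ are less than $E_0+w/4$.

Consider a plane missing these four points. It separates at most as many of the pairs $(p,q')$, $(p',q)$ as of the pairs $(p,q)$, $(p',q')$. If the plane misses $y$, this follows by comparing each point with $y$. If it contains $y$, then it separates both of the latter pairs. Moreover, $\Pi$ separates both of the latter pairs and neither of the former. Thus
$$d_\xi(p,q')+d_\xi(p',q)\le d_\xi(p,q)+d_\xi(p',q')-2w.$$
If $\theta$ is small, the hyperbolic law of cosines gives, uniformly in the four points,
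$$\dist(p,q')+\dist(p',q)\ge\dist(p,q)+\dist(p',q')-w.$$
Hence $E(p,q')+E(p',q)<2E_0-w/2$, a contradiction. So $\nu$ is the Haar measure.

Finally, a constant sequence of surfaces does not equidistribute. Therefore the infimum is not attained.
\end{proof}

\end{document}
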